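\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\pw}{pw}
\newcommand{\bigO}{\mathcal{O}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{\bf Subdivisions and Treewidth \\ of Highly Connected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bollob\'as and Thomason [\emph{European J.\ Combin.}, 1998] and Koml\'os and Szemer\'edi [\emph{Combin.\ Probab.\ Comput.}, 1996] proved that connectivity of order $t^2$ forces a subdivision of $K_t$, and this order is needed. We show that far smaller connectivity already has a strong effect: every $(t+1)$-connected $n$-vertex graph with no subdivision of $K_t$ has treewidth $\bigO(\log n)$ and pathwidth $\bigO(\log^2 n)$. The connectivity is best possible, and so are both bounds when $t$ is large. Indeed, the maximum treewidth of a $k$-connected graph with no subdivision of $K_t$ is $\Theta(n)$ for $k\leq t-2$, is $\Theta(\sqrt n)$ for $k\in\{t-1,t\}$, and is $\Theta(\log n)$ for $t+1\leq k\leq t^2/1000$. The method gives a grid theorem that lists the unavoidable subdivisions in $k$-connected graphs of superlogarithmic treewidth. For an arbitrary excluded graph $H$, we determine exactly the connectivity at which the treewidth becomes sublinear, and to within one the connectivity at which it becomes at most logarithmic.
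\end{abstract}

\section{Introduction}

Bollob\'as and Thomason~\cite{BT} and Koml\'os and Szemer\'edi~\cite{KS} proved that, for some constant $C$, every $Ct^2$-connected graph contains a subdivision of $K_t$. Complete bipartite graphs show that quadratic connectivity is needed. Marshall and Wood~\cite{MW} studied an effect of connectivity that can set in earlier. They asked how much connectivity makes the graphs with no $H$ minor have bounded pathwidth; their conjecture on the $2$-connected case was proved in~\cite{DT,HJMW}. We study the effect of connectivity on width when a subdivision is excluded. Our first result says that the treewidth collapses at connectivity $t+1$.

\begin{theorem}
\label{thm:clique}
Fix $t\geq5$. Every $(t+1)$-connected $n$-vertex graph with no subdivision of $K_t$ has treewidth $\bigO(\log n)$ and pathwidth $\bigO(\log^2 n)$. The same holds for $(t-1)$-connected graphs with minimum degree at least $t+1$.
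\end{theorem}

Neither occurrence of $t+1$ can be replaced by $t$. To see this, take a $5$-connected planar graph with treewidth $\Omega(\sqrt n)$ and add $t-5$ dominant vertices. The result is $t$-connected and has no $K_t$ minor.

One might expect the logarithm to be removable. B\"ohme, Kawarabayashi, Maharry and Mohar~\cite{BKMM} proved that at connectivity linear in $t$, graphs with no $K_t$ \emph{minor} even have a bounded number of vertices. For subdivisions, however, both bounds in Theorem~\ref{thm:clique} are tight, and they stay tight up to quadratic connectivity. Let $\tw_{H,k}(n)$ and $\pw_{H,k}(n)$ be the maximum treewidth and the maximum pathwidth of a $k$-connected graph with at most $n$ vertices and no subdivision of $H$.

\begin{theorem}
\label{thm:phases}
Fix $t\geq5$ and $k\geq1$, and let $H=K_t$.
\begin{enumerate}
\item[(a)] If $k\leq t-2$, then $\tw_{H,k}(n)$ and $\pw_{H,k}(n)$ are $\Theta(n)$.
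\item[(b)] If $k\in\{t-1,t\}$, then $\tw_{H,k}(n)$ and $\pw_{H,k}(n)$ are $\Theta(\sqrt n)$.
\item[(c)] If $t+1\leq k\leq t^2/1000$, then $\tw_{H,k}(n)=\Theta(\log n)$ and $\pw_{H,k}(n)=\Theta(\log^2 n)$.
\end{enumerate}
\end{theorem}

Our most general result is a grid theorem for highly connected graphs. Here $K_j+F$ is the graph obtained from $F$ by adding $j$ dominant vertices.

\begin{theorem}
\label{thm:grid}
For all $k\geq3$ and $h\geq1$ there is a number $c$ with the following property. For every $k$-connected $n$-vertex graph $G$ with treewidth at least $c\log n$, there is an integer $d\in\{3,\dots,k\}$ such that at least one of the following holds:
\begin{enumerate}
\item[(a)] $G$ contains a subdivision of $K_{k-d}+F$ for every graph $F$ with at most $h$ vertices and maximum degree at most $d$;
\item[(b)] $d\leq6$, and $G$ contains a subdivision of $K_{k-d}+F$ for every planar graph $F$ with at most $h$ vertices and maximum degree at most $d$.
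\end{enumerate}
\end{theorem}

Apart from case (b) with $d=6$, each of these families contains $k$-connected graphs with treewidth $\Omega(\sqrt n)$. This allows us to locate the thresholds of Theorem~\ref{thm:phases} for every excluded graph $H$, with at most one value of $k$ left undecided (Theorem~\ref{thm:general}).

The closest earlier work is of two kinds. First, Grohe and Marx~\cite{GM}, Dvo\v{r}\'ak~\cite{Dvorak} and Liu and Thomas~\cite{LT} proved structure theorems for excluded subdivisions. Chudnovsky, Loebl and Seymour~\cite{CLS} showed that a $k$-connected graph of bounded degree with a sufficiently large complete minor contains a subdivision of any given graph of maximum degree $k$. They also observed that a dominant vertex is an obstruction when the degree is unbounded. Lemma~\ref{lem:bigclique} below extends their theorem to unbounded degree. Second, large highly connected graphs with an excluded minor are studied in~\cite{BKMM,KNTW,K7}. From that line of work we take the idea of using Euler's formula in a planar region to force apex vertices.

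Theorems~\ref{thm:clique} and~\ref{thm:grid} are proved in Section~\ref{sec:upper}, and Theorem~\ref{thm:phases} in Section~\ref{sec:lower}. Section~\ref{sec:general} treats arbitrary excluded subdivisions and minors.

\section{Definitions}

Graphs are finite and simple unless stated otherwise, logarithms are binary, and $[r]:=\{1,\dots,r\}$. Implied constants depend on the fixed parameters, such as $t$, $k$ and $H$. We write $\tw(G)$ and $\pw(G)$ for treewidth and pathwidth. Every $n$-vertex graph satisfies $\tw(G)\leq\pw(G)=\bigO(\tw(G)\log n)$, and for fixed $N$, graphs with no $K_N$ minor have pathwidth $\bigO(\sqrt n)$; see~\cite{AST,Bodlaender}.

For $U\subseteq V(G)$, let $N(U)$ be the set of vertices outside $U$ with a neighbour in $U$, and let $N[U]:=U\cup N(U)$. Say $U$ is \emph{connected} if $G[U]$ is. A \emph{separation} is a pair $(X,Y)$ with $X\cup Y=V(G)$ and no edge between $X\setminus Y$ and $Y\setminus X$. Its \emph{order} is $|X\cap Y|$. A $K_N$ minor is given by $N$ disjoint, pairwise adjacent connected sets, called \emph{branch sets}. In a subdivision of $H$, the vertices of $H$ are the \emph{branch vertices}, and the paths replacing the edges are the \emph{routes}.

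Let $\overline{K_j}+F$ be $K_j+F$ without the edges of $K_j$. Given $k$, let $F^+$ be $F$ together with $k^2$ isolated vertices. For $j\leq k$, the graph $\overline{K_j}+F^+$ contains a subdivision of $K_j+F$.

A \emph{fan} from a vertex $v$ to a set $T\not\ni v$ is a set of paths from $v$ to $T$ that are disjoint except at $v$ and meet $T$ only at their last vertices. These last vertices are the \emph{ends} of the fan. Perfect's theorem~\cite{Perfect} states that if there is a fan of size $k$ from $v$ to $T$, then the ends of any smaller fan from $v$ to $T$ are among the ends of some fan of size $k$. A \emph{cross} on distinct vertices $z_1,z_2,z_3,z_4$ consists of a $z_1z_3$-path and a $z_2z_4$-path that are disjoint.

The \emph{grid} on $[r]^2$ joins points that differ by $1$ in one coordinate and agree in the other. Distances between points are measured in the $\ell_\infty$-norm. A \emph{box} of \emph{side} $s$ is a product of two intervals of $s$ integers.

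\section{Proof of Theorems~\ref{thm:clique} and~\ref{thm:grid}}
\label{sec:upper}

We first deal with graphs that have a large complete minor, using the following result of Robertson and Seymour~\cite[(5.4)]{RS13}.

\begin{lemma}
\label{lem:link}
Let $Z$ be a set of vertices in a graph with a $K_N$ minor, where $N\geq\frac32|Z|$. Suppose there is no separation $(X,Y)$ of order less than $|Z|$ such that $Z\subseteq X$ and $X$ misses some branch set. Then any disjoint pairs of vertices in $Z$ can be joined by disjoint paths with no internal vertex in $Z$.
\end{lemma}

The count of touching pockets in the next proof is adapted from Cygan \emph{et~al.}~\cite{CLPPS}.

\begin{lemma}
\label{lem:bigclique}
For all $k\geq3$ and $h\geq1$ there is an integer $N$ such that every $k$-connected graph $G$ with a $K_N$ minor satisfies Theorem~\ref{thm:grid}(a) for some $d\in\{3,\dots,k\}$.
\end{lemma}

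\begin{proof}
Define
$$p:=k+h,\qquad \theta:=p^2,\qquad m:=2^p(h+k^2),\qquad \ell:=m\theta,\qquad \lambda:=(\ell+1)4^\ell,$$
and let $N$ be large in terms of these numbers. A \emph{$q$-pocket} is a connected set $U$ such that $|N(U)|\leq q$ and $N[U]$ misses some branch set. Since branch sets are pairwise adjacent, none is contained in a pocket. Hence each branch set that meets $N[U]$ meets $N(U)$, and there are at most $q$ such branch sets. Let $A$ be the set of vertices that lie in no $\theta$-pocket.

First suppose that $A$ has a subset $A^*$ of size $p$. Replace each vertex of $A^*$ by $p-1$ copies with the same neighbours, let $Z$ be the set of copies, and discard the branch sets that meet $A^*$. Suppose that a separation $(X,Y)$ as in Lemma~\ref{lem:link} exists. Then a copy of some $a\in A^*$ lies in $X\setminus Y$. Let $S:=((X\cap Y)\setminus Z)\cup(A^*\setminus\{a\})$, and let $U$ be the component of $G-S$ containing $a$. Then $|S|\leq\theta$ and $N[U]\subseteq X\cup A^*$. So $U$ is a $\theta$-pocket containing $a$, a contradiction. Thus Lemma~\ref{lem:link} applies and gives a subdivision of $K_p$ in $G$. We may take $d=3$.

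Now assume that $|A|<p$. Let $G':=G-A$, and discard the branch sets that meet $A$. Every $\theta$-pocket of $G$ is disjoint from $A$ and is a $\theta$-pocket of $G'$. So every vertex of $G'$ lies in a $\theta$-pocket of $G'$. From now on, pockets and neighbourhoods are taken in $G'$ unless indicated otherwise.

For a vertex $v$ and a set $B$, there are at most $4^\ell$ maximal connected sets $U\ni v$ with $|N(U)|\leq\ell$ and $N[U]\cap B=\emptyset$. This is the bound on the number of important separators~\cite{Marx,CLL}. Applying it to $\ell+1$ fixed branch sets $B$ shows that each vertex lies in at most $\lambda$ maximal $\ell$-pockets. Say two sets \emph{touch} if they intersect or are adjacent. A maximal $\ell$-pocket that touches a different one, $U$, contains a vertex of $N(U)$. So each maximal $\ell$-pocket touches at most $\ell\lambda+1$ of them, itself included.

Say $v$ and $v'$ are \emph{close} if there are $\ell$-pockets $U\ni v$ and $U'\ni v'$ with $N[U]\cap N[U']\neq\emptyset$. We may take $U$ and $U'$ maximal, and then a maximal $\ell$-pocket containing a vertex of $N[U]\cap N[U']$ touches both. Hence the vertices close to $v$ meet at most $\ell\lambda(\ell\lambda+1)^2$ branch sets.

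Say $v$ is a \emph{fork} if $G'-v$ has three disjoint connected sets, each containing a branch set and a neighbour of $v$. Every branch set $B$ contains a fork, namely the centre of a minimal tree that joins three other branch sets through $B$. Since $N$ is large, we can greedily choose forks $v_1,\dots,v_m$, no two of which are close. Let $U_i$ be a $\theta$-pocket containing $v_i$ with $|N(U_i)|$ minimum. The sets $N[U_i]$ are pairwise disjoint. Let $Z:=\bigcup_iN(U_i)$, so that $|Z|\leq\ell$.

We claim that Lemma~\ref{lem:link} applies to $Z$ in $G'':=G'-\bigcup_iU_i$, using the branch sets that miss every $N[U_i]$. Suppose that $(X,Y)$ is a separation of $G''$ violating the hypothesis. Let $U_i'$ be the component of $G'-(X\cap Y)$ containing $v_i$. Since $Z\subseteq X$, we have $N[U_i']\subseteq X\cup\bigcup_jU_j$. So $U_i'$ is an $\ell$-pocket. As no two of $v_1,\dots,v_m$ are close, the sets $N(U_i')$ are disjoint subsets of $X\cap Y$. The choice of $U_i$ gives $|N(U_i')|\geq|N(U_i)|$. Hence $|X\cap Y|\geq|Z|$, a contradiction. This proves the claim.

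Since $G$ is $k$-connected, it has a fan of size $k$ from $v_i$ to $N_G(U_i)\subseteq N(U_i)\cup A$. The internal vertices of any such fan lie in $U_i$. Since $v_i$ is a fork, there is also a fan of size $3$ with ends in $N(U_i)$. By Perfect's theorem, we may choose the fan of size $k$ so that its set $A_i$ of ends in $A$ has size at most $k-3$. At least $h+k^2$ of the sets $A_i$ are equal to the same set $A'$. Let $d:=k-|A'|$. Each of the corresponding fans has $d$ ends in $Z$.

Given $F$, assign the vertices of $F^+$ to the centres of these fans. For each edge of $F^+$, pair an unused end in $Z$ of one fan with an unused end in $Z$ of the other. Join the pairs in $G''$ by Lemma~\ref{lem:link}. We obtain a subdivision of $\overline{K_{k-d}}+F^+$.
\end{proof}

We turn to graphs with no large complete minor. The next lemma is a weak form of the Two Paths Theorem of Seymour~\cite{Seymour} and Thomassen~\cite{Thomassen}.

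\begin{lemma}
\label{lem:twopaths}
Suppose that $G$ has no cross on $z_1,\dots,z_4$. Then there is a set $D\subseteq V(G)\setminus\{z_1,\dots,z_4\}$ such that $G-D$ is planar and $|N(U)|\leq3$ for each component $U$ of $G[D]$. Moreover, no such component meets four disjoint connected sets, each of which is joined to $\{z_1,\dots,z_4\}$ by four disjoint paths.
\end{lemma}

\begin{proof}
The first assertion is in~\cite{Seymour,Thomassen}. If $U$ meets four such sets, then one of them misses $N(U)$ and so lies in $U$. Each of its four paths meets $N(U)$, which is impossible.
\end{proof}

\begin{lemma}
\label{lem:flat}
For every $N$ there are integers $a$ and $c_0$ such that the following holds for all $r\geq3$. If $G$ has no $K_N$ minor and $\tw(G)\geq c_0r$, then there is a set $A_0$ of at most $a$ vertices, and there are disjoint connected sets $B_x\subseteq V(G)\setminus A_0$ for $x\in[r]^2$, with union $K$, such that:
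\begin{enumerate}
\item[(W1)] $B_x$ and $B_y$ are adjacent whenever $xy$ is an edge of the grid;
\item[(W2)] the four corner sets contain vertices $z_1,\dots,z_4$, in cyclic order, on which $G[K]$ has no cross;
\item[(W3)] if $x$ is not on the boundary of $[r]^2$, then each neighbour of $B_x$ lies in $A_0$ or in some $B_y$ with $\|x-y\|_\infty\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Demaine and Hajiaghayi~\cite{DH} proved that $G$ has a grid minor, and hence a wall, of order linear in $\tw(G)$. The Flat Wall Theorem, with the bounds of Kawarabayashi, Thomas and Wollan~\cite{KTW}, loses only a factor depending on $N$. For suitable $c_0$, it gives a set $A_0$ of at most $12288N^{24}$ vertices and a flat $r$-wall $W$ in $G-A_0$. In particular, $G-A_0$ has a separation $(X,Y)$ such that $V(W)\subseteq Y$, the set $X\cap Y$ lies on the outer cycle of $W$, and $G[Y]$ has no cross on the corners $z_1,\dots,z_4$ of $W$.

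The wall $W$ is a subdivision of a subgraph of the $2r\times r$ grid. Group the columns in consecutive pairs, and put each subdividing vertex with one end of its edge. This partitions $V(W)$ into connected sets $B_x$ that satisfy (W1), with the outer cycle contained in the boundary sets. Let $K$ be the vertex set of the component of $G[Y]$ containing $W$. Extend the sets $B_x$ to a partition of $K$ into connected sets. Then (W2) holds.

Let $x$ be a point not on the boundary. All neighbours of $B_x$ lie in $K\cup A_0$. Suppose that $B_x$ is adjacent to $B_y$ with $\|x-y\|_\infty\geq2$. By symmetry, $y$ is at least two columns to the right of $x$ and is not in the bottom row. Walk from the top-left corner along the top row to the column just right of $x$, down that column, and along the bottom row to the bottom-right corner. Avoiding this walk, join $x$ to the bottom-left corner and $y$ to the top-right corner. This gives a cross in $G[K]$, contradicting (W2). Hence (W3) holds.
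\end{proof}

We call the sets $B_x$ \emph{cells}. For a set $P$ of points, let $K(P):=\bigcup_{x\in P}B_x$. The next lemma routes the edges of a drawing between boxes of arbitrary size.

\begin{lemma}
\label{lem:route}
For every graph $J$ with vertex set $[m]$ and crossing number at most one, there is an integer $\rho$ with the following property. Let $Q_1,\dots,Q_m$ be boxes inside a box $Q_0$, occupying the same rows and ordered from left to right. Assume that at least $\rho$ rows or columns separate them from each other and from the boundary of $Q_0$. Let $P_i$ be a set of $\deg_J(i)$ points directly above the top row of $Q_i$, pairwise at distance at least $\rho$. Take the grid on $Q_0\setminus(Q_1\cup\dots\cup Q_m)$, and if $J$ is non-planar, add the two edges joining opposite corners of $Q_0$. Then this graph contains disjoint paths, one from $P_i$ to $P_j$ for each edge $ij$ of $J$.
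\end{lemma}

\begin{proof}
Draw $J$ on the sphere with the fewest crossings. Remove a small disc around the crossing, or inside a face if there is no crossing. Identify what remains with a square, so that the four cut ends (if any) are the corners. A homeomorphism fixing the boundary moves the vertices to any prescribed interior positions. So we may draw the vertices as disjoint segments of one horizontal line, in order, with all edges leaving upwards. Approximate this drawing in a $\rho\times\rho$ grid, for some $\rho$. The edges, or their halves, become disjoint grid paths that avoid the segments and start directly above them. We may assume that each segment extends only from its first to its last starting point, and is a single point if the vertex is isolated.

Now stretch this grid onto $Q_0$ by increasing maps on rows and columns that send boundary to boundary. Send the row of the segments to the top row of the boxes, the row above it to the row of the sets $P_i$, and all lower rows below the boxes. Send the columns of the $i$-th segment to columns of $Q_i$, with the starting points going to $P_i$. Send all other columns to columns that miss $Q_1,\dots,Q_m$. The spacing assumptions leave room for these maps. The stretched paths are disjoint and avoid the boxes, and the two added edges complete the two crossing edges.
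\end{proof}

\begin{lemma}
\label{lem:main}
For all $k\geq3$, $h$ and $N$ there is a number $c$ with the following property. Let $G$ be a $k$-connected $n$-vertex graph with minimum degree $\delta$, no $K_N$ minor, and $\tw(G)\geq c\log n$. Then there is an integer $d\in\{3,\dots,k\}$ such that:
\begin{enumerate}
\item[(i)] $G$ contains a subdivision of $K_{k-d}+F$ for every planar graph $F$ with at most $h$ vertices and maximum degree at most $d$;
\item[(ii)] if $d\geq4$, then $\delta\leq k-d+6$;
\item[(iii)] if $d\geq4$, then either some $k-d$ vertices can be deleted from $G$ to leave a planar graph, or (i) also holds with `planar' replaced by `of crossing number one'.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ and $c_0$ be given by Lemma~\ref{lem:flat}. Let $m:=(h+k^2)(k+1)$ and $M:=2^am$. Choose $\rho$ so that Lemma~\ref{lem:route} holds for all relevant graphs with at most $m$ vertices. Define
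$$s_0:=\lceil5\log n\rceil+(k+2)(\rho+k)+12,\qquad s_j:=(2M+3)^js_0,\qquad r:=s_{a+1}+2.$$
Then $r=\bigO(\log n)$, so Lemma~\ref{lem:flat} applies if $c$ is large enough. We consider only boxes that avoid the boundary of $[r]^2$.

For a box $Q$, let $A(Q)$ be the set of vertices in $A_0$ with a neighbour in $K(Q)$. Choose $j\geq0$ minimum such that some box $Q$ of side $s_{j+1}$ has $|A(Q)|\leq j$. Such a $j\leq a$ exists. Let $s:=s_j$ and $A:=A(Q)$. By minimality,
\begin{equation}
\label{eq:hom}
A(Q')=A\quad\text{for every box $Q'\subseteq Q$ of side $s$.}
\end{equation}
Let $d:=\max\{3,k-|A|\}$. If $d\geq4$, then $|A|=k-d$ and $G-A$ is $4$-connected.

Let $Q_0$ be the box of side $(2M+1)s$ concentric with $Q$. Let $L_0:=K(Q_0)$, and for $i\in[s]$ let $L_i$ be the union of the cells at distance exactly $i$ from $Q_0$. Each $L_i$ is connected. Let $G_i:=G[L_0\cup\dots\cup L_i]$. By (W3), for $i<s$ every neighbour of $L_i$ in $G-A$ lies in $L_{i-1}\cup L_{i+1}$, where $L_{-1}:=\emptyset$.

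\medskip\noindent\textbf{Claim 1.} \emph{If $d\geq4$, then $G_{s-5}$ is planar and $\delta\leq k-d+6$.}

\smallskip
Apply Lemma~\ref{lem:twopaths} to $G[K]$ and $z_1,\dots,z_4$. Suppose that a component $U$ of $G[D]$ meets $G_{s-5}$. If $U\subseteq V(G_{s-1})$, then all neighbours of $U$ in $G-A$ lie in $K$. So there are at most three of them, contradicting $4$-connectivity. Otherwise $U$ meets each of $L_{s-4},\dots,L_{s-1}$. Each of these is joined to $z_1,\dots,z_4$ by four disjoint paths in $G[K]$, contradicting Lemma~\ref{lem:twopaths}. Hence $G_{s-5}$ is planar.

Suppose that $\delta-|A|\geq7$. For $i<s-5$, each vertex of $G_i$ has at least seven neighbours in the planar graph $G_{i+1}$. Hence
$$7|V(G_i)|\leq2|E(G_{i+1})|\leq6|V(G_{i+1})|.$$
Thus $n\geq(7/6)^{s-5}>n$, since $(7/6)^5>2$. This contradiction proves Claim~1, and hence (ii).

\medskip
Let $x_1,\dots,x_4$ be the corners of $Q_0$ in cyclic order. In the cell of $L_1$ horizontally next to $x_i$, choose a vertex $y_i$ with a neighbour in $B_{x_i}$.

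\medskip\noindent\textbf{Claim 2.} \emph{If $d\geq4$ and $G-A$ is non-planar, then $G-A-L_0$ has a cross on $y_1,\dots,y_4$.}

\smallskip
Suppose not, and apply Lemma~\ref{lem:twopaths} to $G-A-L_0$. Since $G-A$ is $4$-connected, each component $U$ of $G[D]$ has a neighbour in $L_0$, and so meets $L_1$. Each of $L_2,\dots,L_5$ is joined to $y_1,\dots,y_4$ by four disjoint paths running along rows of cells. So $U$ does not meet all of them, implying $U\subseteq V(G_4)$. Hence $G-A-V(G_4)$ is planar. By Claim~1, so is $G_7$. We glue these two planar graphs together.

Let $C$ be a cycle in $L_6$ that passes through each cell of $L_6$ once, in order. In a plane drawing of $G_7$, the connected sets $V(G_5)$ and $L_7$ lie on opposite sides of $C$. Indeed, after contracting each cell of $L_6$, they have at least three common neighbours on the contracted cycle, so they cannot lie on the same side. Let $R$ be the $C$-bridge of $G-A$ containing $L_7$. Since $G-A$ is connected, $R$ contains every vertex of $G-A$ outside $G_7$. It avoids $G_5$, so $C\cup R$ is planar. It has the same attachments as the $C$-bridge of $G_7$ containing $L_7$, and all other $C$-bridges are the same in $G-A$ and in $G_7$.

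A connected graph with a cycle $C$ is planar if and only if the union of $C$ with each $C$-bridge is planar and the overlap graph of the $C$-bridges is bipartite (see~\cite{MT}). The overlap graph depends only on the attachments, so it is the same for $G-A$ as for $G_7$. Therefore $G-A$ is planar. This contradiction proves Claim~2.

\medskip
Place boxes $Q_1,\dots,Q_M$ of side $s$ in the middle rows of $Q_0$, with gaps of $s$ columns between them and at both ends. In each $Q_i$, choose $k$ columns, pairwise at distance at least $\rho$ and at distance at least $k$ from the sides of $Q_i$. For each chosen column, take a vertex in the cell directly above $Q_i$ that has a neighbour in the cell below it. Call these $k$ vertices the \emph{ports} of $Q_i$, and let $T_i$ be the set of them.

\medskip\noindent\textbf{Claim 3.} \emph{For each $i\in[M]$, the graph $G[K(Q_i)\cup T_i\cup A]$ has a fan of size $k$ from some $v_i\in K(Q_i)$ to $T_i\cup A$ with at most $k-3$ ends in $A$.}

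\smallskip
Let $x$ be a point in the column of the second port, at distance at least $k$ from the boundary of $Q_i$. From $x$, three grid paths lead to the first three ports: up, left then up, and right then up. So some $v_i\in B_x$ has a fan of size $3$ to $T_i$ through $K(Q_i)$. By Perfect's theorem, it suffices to find any fan of size $k$ from $v_i$ to $T_i\cup A$.

If there is none, then by Menger's theorem some set $S\not\ni v_i$ with $|S|<k$ separates $v_i$ from $T_i\cup A$ in $G[K(Q_i)\cup T_i\cup A]$. Since $G-S$ is connected, it contains a shortest path $P$ from $v_i$ to a vertex outside $K(Q_i)$. The last vertex of $P$ is not in $A$. So by (W3), $P$ meets each of the $k$ outermost rings of cells of $Q_i$. One of these rings misses $S$. Also, one of the $k$ chosen columns of cells, together with its port, misses $S$. The path $P$, this ring and this column connect $v_i$ to $T_i$ while avoiding $S$. This contradiction proves Claim~3.

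\medskip
We now prove (i) and (iii). Since $M=2^am$, some $m$ of these fans have the same set $A'$ of ends in $A$. We use only their boxes. Choose $A''$ with $A'\subseteq A''\subseteq A$ and $|A''|=k-d$. Let $F$ have at most $h$ vertices and maximum degree at most $d$. Assume that $F$ is planar, or that $F$ has crossing number one, $d\geq4$ and $G-A$ is non-planar.

Form $J$ from $F^+$ by attaching to every vertex one leaf for each $w\in A''\setminus A'$, labelled $w$. Then $J$ has at most $m$ vertices and the same crossing number as $F$. Each vertex of $F^+$ has degree at most $d+|A''|-|A'|=k-|A'|$ in $J$.

Assign the vertices of $J$ to distinct boxes. If $Q_i$ is assigned a vertex $f$ of $F^+$, keep the paths of its fan that end in $A'$, and keep $\deg_J(f)$ of the $k-|A'|$ paths that end at ports. If $Q_i$ is assigned a leaf labelled $w$, take a path from $w$ through $K(Q_i)$ to a port; this exists by~\eqref{eq:hom}. Apply Lemma~\ref{lem:route} to the cells containing the ports used. By (W1), the resulting grid paths lift to disjoint paths in $G$ between these ports. The two added edges, if present, are replaced by the cross from Claim~2. Altogether we obtain a subdivision of $\overline{K_{k-d}}+F^+$ in which $A''$ plays the role of $\overline{K_{k-d}}$.
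\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Take $N$ from Lemma~\ref{lem:bigclique}. If $G$ has a $K_N$ minor, then (a) holds. Otherwise apply Lemma~\ref{lem:main}. Since $\delta\geq k$, part (ii) gives $d\leq6$, and so (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
It suffices to bound the treewidth under the second hypothesis. Let $k:=t-1$ and $h:=t$. Let $G$ be $k$-connected, with $\delta\geq k+2$ and no subdivision of $K_t$. Since $K_t=K_{k-d}+K_{d+1}$ for every $d\leq k$, Lemma~\ref{lem:bigclique} shows that $G$ has no $K_N$ minor, for some $N$ depending only on $t$.

Suppose that $\tw(G)\geq c\log n$, with $c$ from Lemma~\ref{lem:main}. By (ii), $d\leq4$. If $d=3$, then $G$ contains a subdivision of $K_{t-4}+K_4=K_t$. So $d=4$. Deleting any $k-d=t-5$ vertices leaves minimum degree at least $6$, and hence a non-planar graph. Since $K_5$ has crossing number one, (iii) gives a subdivision of $K_{t-5}+K_5=K_t$, a contradiction.
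\end{proof}

\section{Proof of Theorem~\ref{thm:phases}}
\label{sec:lower}

The main task is to show that the logarithms are needed.

\begin{lemma}
\label{lem:example}
Let $t\geq1000$ and $2\leq k\leq t^2/1000$. For every $\ell\geq2$ there is a $k$-connected graph $G$ with $2^{\bigO(\ell)}$ vertices and no subdivision of $K_t$, such that $\tw(G)\geq\ell$ and $\pw(G)\geq\ell^2/6-1$.
\end{lemma}

\begin{proof}
Define graphs $O_i$, each a path with non-crossing chords, as follows. Let $O_0$ be a single edge. The path of $O_{i+1}$ runs through a new vertex, two copies of $O_i$ and another new vertex, and the two new vertices are joined by a chord. Let $O:=O_\ell$. It has maximum degree $3$ and fewer than $2^{\ell+2}$ vertices. Contracting the chords and the copies of $O_0$ shows that $O$ has a complete binary tree of height $\ell$ as a minor. So $\pw(O)\geq\ell/2$.

We build a plane graph $\Gamma$ from horizontal paths $P_1,\dots,P_{\ell+1}$, drawn from bottom to top. The path $P_1$ has a block of $\ell$ consecutive vertices for each vertex of $O$, in order. For each chord of $O$, join the two corresponding blocks by a matching of $\ell$ nested edges below $P_1$. For $i\leq\ell$, divide $P_{i+1}$ into intervals of $k$ vertices, one for each vertex of $P_i$, and join each vertex of $P_i$ to its interval of \emph{children}. Write $P_{\ell+1}=(y_1,\dots,y_q)$. These vertices lie on the outer face.

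Obtain $G$ from $\Gamma$ by replacing each $y_i$ by an independent set $V_i$ of size $k$. Join $V_i$ completely to $V_{i-1}$, to $V_{i+1}$ and to the parent of $y_i$. Let $V^*:=\bigcup_iV_i$. Then $G$ has $2^{\bigO(\ell)}$ vertices. The graph $G[V^*]$ is $k$-connected, and every other vertex has a fan of size $k$ to $V^*$ through its descendants. So $G$ is $k$-connected.

Next we bound the width. In each of $P_2,\dots,P_\ell$, contract the descendants of each vertex of $P_1$. This gives a minor of $G$ with disjoint $\ell\times\ell$ grids $R_u$ for $u\in V(O)$. In particular, $\tw(G)\geq\ell$. For each edge $uv$ of $O$, there are $\ell$ disjoint paths in this minor, each consisting of a row or column of $R_u$ and a row or column of $R_v$.

Let $(X_1,X_2,\dots)$ be a path decomposition of this minor. The unions of a row and a column of $R_u$ are connected and pairwise intersecting, so some bag $X_{p(u)}$ meets them all. Suppose that $uv\in E(O)$ and $p(u)\leq i\leq p(v)$. Then $X_i$ has at least $\ell$ vertices in $R_u\cup R_v$. Otherwise $X_i$ misses a row and a column of each grid, and one of the $\ell$ paths. Their union is connected and meets $X_{p(u)}$ and $X_{p(v)}$ but not $X_i$, which is impossible. Order $V(O)$ by the value of $p$. Since cutwidth is at least pathwidth~\cite{Bodlaender}, at least $\ell/2$ edges leave some initial segment. Let $i$ be the largest value of $p$ on this segment. Each vertex of $O$ is incident with at most three edges, so $|X_i|\geq\ell^2/6$.

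Finally, suppose that $G$ contains a subdivision of $K_t$. If $V_i$ contains $b$ branch vertices, then each route between two of them has an internal vertex in $N(V_i)$. Thus $\binom b2\leq2k+1$, and
$$b\leq2\sqrt k+2\leq t/15.$$
The routes that avoid $V^*$ lie in the plane graph $\Gamma$, so there are at most $3t$ of them. Cut each of the other routes at its vertices in $V^*$. Let $J$ be the graph whose vertices are $y_1,\dots,y_q$ and the branch vertices outside $V^*$. Each piece of a cut route gives an edge of $J$ between its ends, where $y_i$ represents every vertex of $V_i$ and loops are ignored.

The graph $J$ inherits a plane drawing from $\Gamma$ with $y_1,\dots,y_q$ on the outer face. Every edge of $J$ is incident with some $y_i$. So $J$ is $2$-outerplanar, and $\tw(J)\leq5$ by~\cite{Bodlaender}. Hence there is a set $X$ of at most six vertices of $J$ such that each component of $J-X$ represents at most $t/2$ branch vertices.

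The set $X$ represents at most $6t/15=0.4t$ branch vertices. So at least $\frac12(0.6t)(0.1t)=0.03t^2$ pairs of branch vertices are represented in different components of $J-X$. The route of such a pair either avoids $V^*$ or has an internal vertex in some $V_i$ with $y_i\in X$. There are at most $3t+6k\leq0.009t^2$ such routes, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phases}]
For each $d\geq3$, a random $d$-regular graph is, with high probability, $d$-connected and an expander, and so has linear treewidth~\cite{BollobasBook,Bollobas88}. Taking $d=t-2$ gives (a), since no vertex has degree $t-1$.

For the lower bound in (b), subdivide each face of the icosahedron into $m^2$ triangles. This gives a $5$-connected planar graph with $\bigO(m^2)$ vertices and treewidth $\Omega(m)$. Now add $t-5$ dominant vertices. For the upper bound, Lemma~\ref{lem:bigclique} with $k=t-1$ shows that the graphs concerned have no $K_N$ minor, for some fixed $N$.

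The hypothesis of (c) implies $t>1000$. So (c) follows from Theorem~\ref{thm:clique} and Lemma~\ref{lem:example}.
\end{proof}

\section{Other Forbidden Subdivisions and Minors}
\label{sec:general}

Theorem~\ref{thm:grid} suggests the following parameters. For a graph $H$, let $a_d(H)$ be the least number of vertices whose deletion leaves a graph of maximum degree at most $d$. Let $p_d(H)$ be the least number whose deletion leaves a \emph{planar} graph of maximum degree at most $d$. Let $g_1(H)$ be the least $k\geq3$ such that
\begin{equation}
\label{eq:first}
a_d(H)\leq k-d\quad\text{for }3\leq d\leq k.
\end{equation}
Let $g_2(H)$ be the least $k\geq3$ that satisfies both~\eqref{eq:first} and
\begin{equation}
\label{eq:second}
p_d(H)\leq k-d\quad\text{for }3\leq d\leq\min\{k,5\}.
\end{equation}
Each condition remains true when $k$ increases. For example, $g_1(K_t)=t-1$ and $g_2(K_t)=t+1$ for $t\geq5$. To show that these are the right parameters, we need planar examples.

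\begin{lemma}
\label{lem:planar}
For $d\in\{3,4,5\}$ and $m\geq1$, there is a $d$-regular $d$-connected planar graph with $\bigO(m^2)$ vertices and treewidth $\Omega(m)$.
\end{lemma}

\begin{proof}
Let $D$ be the dual of the subdivided icosahedron used above. It is a cubic $3$-connected graph of treewidth $\Omega(m)$, which settles $d=3$. It is a fullerene, and hence cyclically $5$-edge-connected~\cite{Doslic}. So every edge cut of size at most $4$ has a single vertex or two adjacent vertices on one side. Take a perfect matching in $D$. Double the edges in the matching if $d=4$, and double the other edges if $d=5$. The result is a $d$-regular $d$-edge-connected plane multigraph.

Let $\Pi$ be the octahedron if $d=4$, and the icosahedron if $d=5$. Replace each vertex of the multigraph by a \emph{piece} $\Pi-v$, attaching its $d$ edges to the $d$ neighbours of $v$ in cyclic order. The new graph is simple, planar and $d$-regular, and has $D$ as a minor.

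Now delete at most $d-1$ vertices. If each piece loses at most $d-2$ of them, then each piece stays connected, since $\Pi$ is $d$-connected. At most $d-1$ edges between pieces are lost, so the graph stays connected. Otherwise all the deleted vertices lie in one piece. The other pieces form a connected graph, and every surviving vertex of this piece has a path to them, again since $\Pi$ is $d$-connected.
\end{proof}

\begin{theorem}
\label{thm:general}
Fix a graph $H$ and an integer $k\geq3$.
\begin{enumerate}
\item[(a)] If $k<g_1(H)$, then $\tw_{H,k}(n)$ and $\pw_{H,k}(n)$ are $\Theta(n)$.
\item[(b)] If $k\geq g_1(H)$, then both are $\bigO(\sqrt n)$. If also $k<g_2(H)$, then both are $\Theta(\sqrt n)$.
\item[(c)] If $k>g_2(H)$, then $\tw_{H,k}(n)=\bigO(\log n)$ and $\pw_{H,k}(n)=\bigO(\log^2n)$. The same holds if $k=g_2(H)$ and $p_6(H)\leq k-6$.
\end{enumerate}
\end{theorem}

\begin{proof}
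Suppose that $K_{k-d}+R$ contains a subdivision of $H$. For each vertex of $K_{k-d}$ that is used, delete from $H$ the corresponding branch vertex, or one end of the corresponding edge. At most $k-d$ vertices are deleted, and $R$ contains a subdivision of what remains.

If~\eqref{eq:first} fails for some $d$, let $R$ be a $d$-regular $d$-connected graph of linear treewidth. If~\eqref{eq:second} fails for some $d$, let $R$ be given by Lemma~\ref{lem:planar}. In both cases $K_{k-d}+R$ is $k$-connected and has no subdivision of $H$. This gives the lower bounds.

Let $h:=|V(H)|$. If~\eqref{eq:first} holds, then for each $d\in\{3,\dots,k\}$, the graph $H$ is a subgraph of one of the graphs in Theorem~\ref{thm:grid}(a). So by Lemma~\ref{lem:bigclique}, the $k$-connected graphs with no subdivision of $H$ exclude a fixed complete minor. This proves (b).

For (c), condition~\eqref{eq:second} similarly rules out Theorem~\ref{thm:grid}(b) with $d\leq5$. The case $d=6$ arises only when $k\geq6$, and is ruled out if $p_6(H)\leq k-6$. When $k>g_2(H)$ this inequality holds, since~\eqref{eq:second} for $k-1$ gives $p_6(H)\leq p_5(H)\leq k-6$.
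\end{proof}

The middle range can be empty. Let $H=K_{t,t}$ with $t\geq12$. Then $a_d(H)=\min\{t,2(t-d)\}$ for $d\leq t$, and $p_d(H)\leq t$. Hence $g_1(H)=g_2(H)=\lfloor3t/2\rfloor\geq p_6(H)+6$. So the maximum treewidth falls directly from $\Theta(n)$ to $\bigO(\log n)$ at connectivity $\lfloor3t/2\rfloor$.

Logarithmic treewidth has algorithmic consequences. A tree decomposition of width $\bigO(\tw(G))$ can be found in time $2^{\bigO(\tw(G))}n$~\cite{BDDFLP}. Given one, Hamiltonicity~\cite{BCKN}, maximum independent set and $3$-colourability can be solved in time $2^{\bigO(\tw(G))}n^{\bigO(1)}$. So these problems take polynomial time on the graphs in Theorems~\ref{thm:clique} and~\ref{thm:general}(c).

For minors the degree conditions disappear. Let $\alpha(H)$ be the least number of vertices whose deletion makes $H$ planar.

\begin{proposition}
Let $H$ be non-planar. Every $(\alpha(H)+6)$-connected $n$-vertex graph with no $H$ minor has treewidth $\bigO(\log n)$, while some $(\alpha(H)+4)$-connected graphs with no $H$ minor have treewidth $\Omega(\sqrt n)$.
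\end{proposition}

\begin{proof}
Every planar graph is a minor of a planar graph of maximum degree $3$. So $H$ is a minor of $K_{\alpha(H)}+F$ for some such graph $F$. Apply Lemma~\ref{lem:main} with $k=\alpha(H)+6$ and $N=|V(H)|$, noting that $d\leq6$. For the lower bound, add $\alpha(H)-1$ dominant vertices to a $5$-connected planar graph of treewidth $\Omega(\sqrt n)$.
\end{proof}

Marshall and Wood~\cite{MW} asked whether connectivity depending only on the feedback vertex number $\tau(H)$ bounds the pathwidth of graphs with no $H$ minor. Since $\alpha(H)\leq\tau(H)$, connectivity $\tau(H)+6$ gives pathwidth $\bigO(\log^2n)$. Our argument does not give a constant bound there. For subdivisions no such bound holds at connectivity linear in $\tau(H)$: by Theorem~\ref{thm:phases} and~\cite{BT,KS}, the connectivity that bounds the pathwidth when a subdivision of $K_t$ is excluded is $\Theta(t^2)$.

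Theorem~\ref{thm:general} leaves at most one value of $k$ undecided for each $H$. We expect no new behaviour at that value.

\begin{conjecture}
For every graph $H$ and for $k=g_2(H)$, the function $\tw_{H,k}(n)$ is either $\Theta(\sqrt n)$ or $\bigO(\log n)$.
\end{conjecture}

We have made no attempt to optimise the constants. Does Theorem~\ref{thm:clique} hold with treewidth at most $t^{\bigO(1)}\log n$? And for a general graph $H$, at what connectivity does the logarithm give way to a constant?

\end{document}
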